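\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathrm G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\f}{\varphi}
\newcommand{\W}{\wedge}
\newcommand{\x}{\mathbf x}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Complete ERP G$_2$-structures and the Laplacian flow]{Complete extremally Ricci-pinched G$_{\mathbf 2}$-structures and the Laplacian flow}
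\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simply connected complete extremally Ricci-pinched closed G$_2$-structures of bounded scalar curvature. Their torsion has constant norm and, unless it vanishes, they come from complete maximal submanifolds of the pseudo-hyperbolic space $\HH^{3,2}$. Consequently, every complete extremally Ricci-pinched structure of bounded scalar curvature generates an eternal Laplacian flow which is self-similar on the universal cover. In the compact case, we show that the manifold fibres over a 3-orbifold and we describe the limits of the flow. We also construct the first compact examples that are not locally homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

A closed $\G_2$-structure on a 7-manifold $M$ is a closed 3-form $\f$ whose stabilizer at every point is $\G_2$. It determines a Riemannian metric $g_\f$ and an orientation, and its failure to be parallel is measured by a 2-form $\tau$ with $d*\f=\tau\W\f$. The Laplacian flow $\partial_t\f=\Delta_\f\f$ was proposed by Bryant \cite{Bry} as a way of deforming such structures towards torsion-free ones. On compact manifolds it has a unique short-time solution \cite{BrXu}, but few long-time solutions are understood.

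A closed $\G_2$-structure is called \emph{extremally Ricci-pinched} (\emph{ERP}) if
\begin{equation}\label{ERP}
d\tau=\tfrac16|\tau|^2\f+\tfrac16*(\tau\W\tau).
\end{equation}
For compact $M$, this is the equality case of Bryant's estimate $\int\Scal^2\le3\int|\Ric|^2$, and it forces $|\tau|$ to be constant. Fino and Raffero \cite{FiRa} proved that, if $\f$ is ERP and $|\tau|$ is a non-zero constant, then
\begin{equation}\label{sol}
\f(t)=\f+\frac{6}{|\tau|^2}\left(e^{|\tau|^2t/6}-1\right)d\tau
\end{equation}
solves the Laplacian flow for all $t\in\R$ and remains ERP. They also observed that this solution is never self-similar on a compact manifold, because of \cite{Lin}.

More is known under additional assumptions. The first examples \cite{Bry,Lau} are homogeneous. Lauret and Nicolini \cite{LaNi,LaNi2} classified the left-invariant ERP structures on Lie groups and showed that they are steady solitons. Ball \cite{Bal} classified the homogeneous ones. He also attached three tensors $A,N,S$ to an ERP structure of constant torsion norm, and proved that the structures with $A=N=0$ come from maximal spacelike submanifolds of $\HH^{3,2}$ and are steady solitons on the universal cover. These include a complete inhomogeneous example. On the other hand, he found local examples with $A\neq0$ and with $N\ne0$. Compact examples appear in \cite{KaLa,Bal}. Recently, Kennon \cite{Ken} gave several characterizations of compact ERP structures, one of them through the formula \eqref{sol}, and pointed out that all known compact examples are locally homogeneous.

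In this paper we show that no symmetry or algebraic assumption is needed in the complete case. In Section \ref{NormSect} we prove that a complete ERP structure of bounded scalar curvature has constant torsion norm (Theorem \ref{NormThm}). We also prove that, on any manifold, the flow can preserve the ERP condition only if $|\tau|$ is constant, so that the hypothesis of \cite{FiRa} is necessary for its conclusion.

Section \ref{MainSect} contains the main result, Theorem \ref{MainThm}. If $\f$ is a complete ERP structure with bounded scalar curvature and $\tau\not\equiv0$, then the universal cover of $M$ is $\Sigma\times\R^4$ for a complete maximal submanifold $\Sigma\subset\HH^{3,2}$, and the eternal solution \eqref{sol} lifts to the self-similar solution given by dilating $\R^4$. Together with the solution of the asymptotic Plateau problem by Seppi, Smith and Toulisse \cite{SST}, this classifies the simply connected structures by certain 2-spheres in the Grassmannian of 2-planes in $\R^4$.

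In Section \ref{CptSect} we show that a compact ERP manifold with $\tau\not\equiv0$ is finitely covered by a $T^4$-bundle over an aspherical 3-manifold, and we find the limits of the flow as $t\to\pm\infty$. It follows that Bryant's homogeneous example has no compact quotient, contrary to what is stated in \cite{Bry} and in several later papers. In Section \ref{ExSect} we construct infinitely many compact ERP manifolds that are not locally homogeneous.

We leave one question open. We do not know whether $|\tau|$ can be non-constant when the metric is incomplete, or complete with unbounded scalar curvature.

\section{Preliminaries}

Manifolds are connected, $\Delta=\dv\nabla$ on functions, and $(i,j,k)$ denotes a cyclic permutation of the relevant three indices whenever all three letters occur together.

\subsection{ERP closed G$_2$-structures}
A basis $(e^1,\dots,e^7)$ of $T^*_pM$ is \emph{adapted} if
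\[
\f=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
\]
Such a basis is oriented and orthonormal. For a closed $\G_2$-structure, $\tau$ takes values in $\mathfrak g_2\subset\Lambda^2$, and we have $\Delta_\f\f=d\tau$ and $\Scal=-\frac12|\tau|^2$. We call $\f$ \emph{complete} if $g_\f$ is complete, and a \emph{steady soliton} if $\Delta_\f\f=\mathcal L_V\f$ for some vector field $V$. We use the following facts from \cite[Sect.~4.6]{Bry}; see also \cite[Sect.~3]{FiRa}.

\begin{proposition}[\cite{Bry}]\label{BryProp}
Let $\f$ be ERP.
\begin{enumerate}[i)]
\item We have $d|\tau|^2=\frac29*(\tau^3)$ and $d(\tau^3)=0$, so $|\tau|^2$ is harmonic. Moreover, $|\Ric|\le C|\tau|^2$ for a universal constant $C$.
\item If $|\tau|$ is a non-zero constant, then $TM=P\oplus Q$ is an orthogonal sum of integrable subbundles of ranks $3$ and $4$, with closed volume forms
\[
dV_P=-|\tau|^{-2}*(\tau\W\tau),\qquad dV_Q=-|\tau|^{-2}\,\tau\W\tau .
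\]
In suitable adapted bases $P=\langle e_1,e_2,e_3\rangle$. The form $\tau$ is an anti-self-dual section of $\Lambda^2Q^*$, and $\Ric=-\frac16|\tau|^2g_\f|_P$.
\end{enumerate}
\end{proposition}

In case ii), we can always rescale $\f$ so that $|\tau|^2=18$.

\subsection{Maximal submanifolds}\label{model}
Fix a volume form $\nu$ on $\R^4$. The formula $\alpha\W\beta=2\langle\alpha,\beta\rangle\nu$ defines an inner product of signature $(3,3)$ on $\Lambda^2(\R^4)^*$, and we put $\HH^{3,2}=\{x:\langle x,x\rangle=-1\}$. Let $\Sigma\subset\HH^{3,2}$ be a spacelike 3-dimensional submanifold with position vector $\x$. It is \emph{maximal} if its mean curvature vanishes, that is, if $\Delta\x=3\x$. If $\Sigma$ is complete, the orthogonal projection onto a positive definite 3-plane does not decrease lengths on $\Sigma$, so it is a covering map. Hence a complete spacelike immersion is an embedding onto an entire graph over $\R^3$.

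We recall Ball's construction \cite{Bal}, which builds on \cite{Bar}. Each $T_x\Sigma$ is the space of self-dual forms of a unique inner product $g_x$ on $\R^4$ with volume form $\nu$. Regard $\x$ as a 2-form on $\Sigma\times\R^4$. For exactly one orientation of $\Sigma$,
\[
\f_\Sigma=dV_\Sigma+d\x
\]
is a closed $\G_2$-structure. Its metric is $g_\Sigma+g_x$, which is complete when $\Sigma$ is, and $*\f_\Sigma=\nu+*_\Sigma d\x$. If $\Sigma$ is maximal, then $d*\f_\Sigma=3\x\W\f_\Sigma$. Thus $\tau=3\x$, $|\tau|^2=18$, and $\f_\Sigma$ is ERP with $P=T\Sigma$ and $Q=\R^4$.

An isomorphism between two such structures preserves $P$ and $Q$, so it has the form $(x,y)\mapsto(f(x),h(y))$. The map $h$ is an isometry between flat metrics and preserves $\nu$, so it is affine with linear part $A\in\SL(4,\R)$. Since $\tau$ is preserved, $f$ is given by the action of $A$ on 2-forms. The same holds for local isomorphisms. In particular, for complete $\Sigma$,
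\begin{equation}\label{Aut}
\mathrm{Aut}(\f_\Sigma)=G_\Sigma\ltimes\R^4,\qquad G_\Sigma=\{A\in\SL(4,\R):A\cdot\Sigma=\Sigma\}.
\end{equation}
The closed subgroup $G_\Sigma$ acts properly on $\Sigma$, because $x\mapsto g_x\in\SL(4,\R)/\mathrm{SO}(4)$ is equivariant.

\section{The norm of the torsion form}\label{NormSect}

\begin{theorem}\label{NormThm}
Let $\f$ be an ERP closed $\G_2$-structure. Then $|\tau|$ is constant in each of the following cases:
\begin{enumerate}[1)]
\item $\f$ is complete and has bounded scalar curvature;
\item $\f$ belongs to a solution of the Laplacian flow, defined on a non-trivial time interval, all of whose members are ERP.
\end{enumerate}
\end{theorem}

We study the level sets of $a=\frac12|\tau|^2$ on the open set $U=\{da\ne0\}$. Level sets of $|\tau|$ were used in \cite{Bal} for a different class of closed $\G_2$-structures.

Every element of $\mathfrak g_2$ is conjugate into a maximal torus. So at each point there is an adapted basis with
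\[
\tau=\lambda_1\omega_1+\lambda_2\omega_2+\lambda_3\omega_3,\qquad(\omega_1,\omega_2,\omega_3)=(e^{23},e^{45},e^{67}),\qquad\textstyle\sum\lambda_i=0 .
\]
Setting $\sigma=\lambda_1\lambda_2\lambda_3$, we have
\[
\textstyle\sum\lambda_i^2=2a,\qquad\lambda_j\lambda_k=\lambda_i^2-a,\qquad\lambda_i^3=a\lambda_i+\sigma,
\]
and Proposition \ref{BryProp} gives $da=\frac23\sigma e^1$. Changing the signs of $e^1,e^3,e^5,e^7$ if necessary, we may assume that $\sigma\geq0$. Then $\sigma=\frac32|da|$, $w=\log\sigma$ and $\eta=e^1$ are smooth on $U$. So are the unit vector field $n$ dual to $\eta$ and the forms
\[
\omega=\iota_n\f=\textstyle\sum\omega_i,\qquad\psi_+=\f-\eta\W\omega,\qquad\psi_-=-\iota_n*\f,
\]
\[
\Omega=\tfrac1{2\sigma}\,\iota_n*(\tau\W\tau)=\textstyle\sum\lambda_i^{-1}\omega_i .
\]
We never differentiate the basis or the $\lambda_i$, so repeated eigenvalues cause no difficulty.

Each level set $N\subset U$ carries the $\mathrm{SU}(3)$-structure $(\omega,\psi_++i\psi_-)$, and $*\f=\frac12\omega^2-\eta\W\psi_-$. We write $T_pN=E_1\oplus E_2\oplus E_3$, where $\omega_i$ is the area form of $E_i$. The following identities hold for $X\in TN$, as one checks on $X=e_2$:
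\begin{equation}\label{su3}
\begin{gathered}
\iota_X\psi_+\W\omega=X^\flat\W\psi_-,\qquad\iota_X\psi_+\W\psi_-=2\iota_XdV_N,\\
(\iota_X\psi_+)^2\W\omega=2|X|^2dV_N .
\end{gathered}
\end{equation}
For a form $\alpha$ with $\iota_n\alpha=0$, we write $d\alpha=d_N\alpha+\eta\W\dot\alpha$, where $\dot\alpha=\mathcal L_n\alpha$. Equation \eqref{ERP} becomes
\begin{equation}\label{ERP2}
d\tau=\tfrac a3\f+\tfrac13\sigma\eta\W\Omega=\tfrac a3\psi_++\tfrac13\eta\W\textstyle\sum\lambda_i^2\omega_i .
\end{equation}

\begin{lemma}\label{StrLem}
On $U$ we have $\dot\tau=\frac13\sum\lambda_i^2\omega_i$ and
\begin{equation}\label{str}
\dot\psi_+=\sigma\,d_N(\omega/\sigma),\qquad\sigma\,d_N(\psi_-/\sigma)=\omega\W(\tau-\dot\omega),\qquad d_N\Omega=\tfrac23\psi_+ .
\end{equation}
Moreover,
\begin{equation}\label{omegadot}
\dot\omega=\textstyle\sum_i\left(h_i\omega_i+L_i+\iota_{X_i}\psi_+\right),
\end{equation}
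where $L_i\in E_j^*\W E_k^*$ has type $(1,1)$ and $X_i$ is the $E_i$-component of $\nabla w$. The numbers $m_i=h_i-\frac13\lambda_i$ and $H=\sum h_i=\sum m_i$ satisfy
\begin{equation}\label{traces}
H=-\dot w,\qquad\textstyle\sum\lambda_im_i=0,\qquad\sum\lambda_i^2m_i=-\frac23\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $\dot\tau$ is part of \eqref{ERP2}. Since $\sigma\eta$ is closed, $d\eta=\eta\W d_Nw$. The equations \eqref{str} are then the $\eta$-components of $d\f=0$, of $d*\f=\tau\W\f$, and of the exterior derivative of the first equality in \eqref{ERP2}.

Any 2-form on $N$ can be written as in \eqref{omegadot} with some $X_i\in E_i$. From $d\f=0$ we also get $d_N\psi_+=0$, so $d_N\psi_-$ has type $(2,2)$. The $(3,1)+(1,3)$ part of the second equation in \eqref{str}, together with \eqref{su3}, now gives $\sum X_i^\flat=d_Nw$.

Finally, view 2-forms as maps $TN\to T^*N$. The endomorphism $\mathsf t=\omega^{-1}\tau$ acts on $E_i$ as $\lambda_i$, and $\dot{\mathsf t}=\omega^{-1}\dot\tau-\omega^{-1}\dot\omega\,\mathsf t$. Hence $\tr(\mathsf t^{r-1}\dot{\mathsf t})=-2\sum\lambda_i^rm_i$. We obtain \eqref{traces} by differentiating $\det\mathsf t=\sigma^2$, $\tr\mathsf t=0$ and $\tr\mathsf t^2=4a$, and using $\dot a=\frac23\sigma$.
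\end{proof}

Let $T$ be the smooth non-negative endomorphism of $TM$ defined by $\langle TX,X\rangle=|\iota_X\tau|^2$, and denote this quantity by $|X|_T^2$. On $U$ we have $Tn=0$ and $T=\lambda_i^2$ on $E_i$. The next inequality is the main step.

\begin{proposition}\label{KeyProp}
On $U$,
\[
\dv(T\nabla w)+\tfrac32\langle\nabla a,\nabla w\rangle\ \ge\ |\nabla w|_T^2+\frac{4\sigma^2}{9a}.
\]
\end{proposition}

\begin{proof}
The flow of $n/\sigma$ maps level sets to level sets, so $\alpha\mapsto\dot\alpha/\sigma$ commutes with $d_N$. Applying this operator to $d_N\Omega=\frac23\psi_+$ and using \eqref{str}, we find that
\[
K=\sigma^{-1}\left(\dot\Omega-\tfrac23\omega\right)\quad\text{satisfies}\quad d_NK=0 .
\]
Since $\Omega=\omega\tau^{-1}\omega$, we have
\[
\dot\Omega=\dot\omega(\mathsf t^{-1}\cdot,\cdot)+\dot\omega(\cdot,\mathsf t^{-1}\cdot)-\dot\tau(\mathsf t^{-1}\cdot,\mathsf t^{-1}\cdot).
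\]
As $\lambda_j^{-1}+\lambda_k^{-1}=-\lambda_i^2/\sigma$, this gives
\[
\sigma K=\sum_i\Big(\frac{2h_i}{\lambda_i}-1\Big)\omega_i-\frac1\sigma\sum_i\lambda_i^2\left(L_i+\iota_{X_i}\psi_+\right).
\]
We now expand both sides of
\[
d_N(K\W\psi_-/\sigma)=K\W d_N(\psi_-/\sigma)=\sigma^{-1}K\W\omega\W(\tau-\dot\omega).
\]
By \eqref{su3}, the left-hand side is $-2\dv_N(\sigma^{-3}T\nabla w)\,dV_N$. By \eqref{su3} and $L_i^2\W\omega=-|L_i|^2dV_N$, the right-hand side is $\sigma^{-2}dV_N$ times
\[
\sum_i\Big(\frac{2h_i}{\lambda_i}-1\Big)(h_i-H-\lambda_i)+\frac1\sigma\sum_i\lambda_i^2\left(2|X_i|^2-|L_i|^2\right).
\]
The first sum equals $-2Y/\sigma$, where $Y=\sum_i\lambda_j\lambda_k\,h_i(H-h_i)$. For $Z$ tangent to the level sets, $d\eta=\eta\W d_Nw$ implies $\dv Z=\dv_NZ-\langle Z,\nabla w\rangle$. Therefore
\begin{equation}\label{ident}
\dv(T\nabla w)=|\nabla w|_T^2+\tfrac12\textstyle\sum\lambda_i^2|L_i|^2+Y .
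\end{equation}

It remains to estimate $Y$. By \eqref{traces},
\[
Y=-\tfrac13\sigma H-\textstyle\sum\lambda_i^2m_i^2-a\left(H^2-\sum m_i^2\right).
\]
Put $\mu_i=\lambda_j-\lambda_k$ and $\delta=\sum\lambda_i^2\mu_i$. Then $\sum\mu_i^2=6a$, $\sum\lambda_i^2\mu_i^2=2a^2$, and $\delta^2=4a^3-27\sigma^2$ is the discriminant of the $\lambda_i$. The vectors $(1,1,1)$, $\lambda$, $\mu$ form an orthogonal basis of $\R^3$. So \eqref{traces} says that $m_i=\frac13H+b\mu_i$ for some $b$ with $b\delta=-\frac23(aH+\sigma)$. Substituting, and using $4a^2b^2\ge(b\delta)^2/a$, we get
\[
Y=-\tfrac13\sigma H-\tfrac89aH^2-\tfrac23Hb\delta+4a^2b^2\ \ge\ \sigma H+\frac{4\sigma^2}{9a}.
\]
Since $\sigma H=-\sigma\dot w=-\frac32\langle\nabla a,\nabla w\rangle$, the claim follows from \eqref{ident}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NormThm}]
1) Let $a_0>0$ be an upper bound for $a$, so that $T\le2a_0$. For a positive integer $p$ divisible by $4$, the function $\sigma^{p/2}$ and the vector field $Z=\frac1p\left(T\nabla\sigma^p+\frac32\sigma^p\nabla a\right)$ are smooth on $M$. As $a$ is harmonic, Proposition \ref{KeyProp} gives
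\[
\dv Z\ge\frac{4(p+1)}{p^2}\,|\nabla\sigma^{p/2}|_T^2+\frac4{9a_0}\sigma^{p+2}
\]
on $U$. This extends to $\overline U$ by continuity and is trivial elsewhere.

Let $B_r$ denote the balls about an arbitrary fixed point. Choose a Lipschitz function $0\le\chi\le1$, equal to $1$ on $B_p$ and to $0$ outside $B_{2p}$, with $|\nabla\chi|\le1/p$. Multiply the inequality by $\chi^{p+2}$ and integrate by parts. Absorbing the term containing $\nabla\sigma^{p/2}$ by Young's inequality, and using $|\nabla a|=\frac23\sigma$, we obtain
\begin{align*}
\frac4{9a_0}\int(\chi\sigma)^{p+2}&\le\frac{(p+2)^2}{4(p+1)}\int(\chi\sigma)^p|\nabla\chi|_T^2+\frac{p+2}p\int(\chi\sigma)^{p+1}|\nabla\chi|\\
&\le\frac{a_0}p\int(\chi\sigma)^p+\frac2p\int(\chi\sigma)^{p+1}.
\end{align*}
Let $I_p$ be the $L^{p+2}$-norm of $\chi\sigma$ for the normalized measure on $B_{2p}$. H\"older's inequality yields $\frac4{9a_0}I_p^2\le(a_0+2I_p)/p$, so $I_p\to0$ as $p\to\infty$. The Ricci tensor is bounded, so $\mathrm{Vol}(B_{2p})\le e^{Cp}$ by Bishop's theorem. Thus $\|\sigma\|_{L^{p+2}(B_1)}\le e^CI_p$, and $\sigma$ vanishes on $B_1$. Hence $da=0$.

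2) Suppose that $U\neq\emptyset$ at the given time, and fix a point of $U$. By \eqref{ERP2}, the variation $\partial_t\f=d\tau$ is induced by the variation of the adapted basis given by $\partial_te^1=0$ and $\partial_t\xi=\frac16\lambda_i^2\xi$ for $\xi\in E_i^*$. It follows that $\partial_t(*\f)=\frac a3*\f-\frac16\tau^2$. Differentiating $d*\f=\tau\W\f$ in time gives
\[
\partial_t\tau\W\f=\tfrac13da\W*\f+\tfrac a3\tau\W\f-\tfrac43\tau\W d\tau=\tfrac13(\sigma\omega+a\tau)\W\f .
\]
Hence $\partial_t\tau=\frac13(\sigma\omega+a\tau)=\frac13\sum\lambda_i^3\omega_i$ on $U$. This means that the components of $\tau$ in the moving basis are stationary to first order. Since \eqref{ERP} holds at all times, the same is true for $d\tau$, and so $\iota_n\partial_td\tau=\frac19\sum\lambda_i^4\omega_i$. We compare this with $\iota_nd\,\partial_t\tau=\frac13\mathcal L_n(\sigma\omega+a\tau)$. The $\omega_i$-components give
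\[
\sigma(h_i-H)+\tfrac23\sigma\lambda_i+\tfrac a3\lambda_i^2=\tfrac13\lambda_i^4=\tfrac13(a\lambda_i^2+\sigma\lambda_i).
\]
Thus $m_i=H-\frac23\lambda_i$ and $\sum\lambda_im_i=-\frac43a\ne0$, contradicting \eqref{traces}.
\end{proof}

\section{The Laplacian flow starting from a complete ERP structure}\label{MainSect}

\begin{theorem}\label{MainThm}
Let $\f$ be a complete ERP closed $\G_2$-structure on $M$ with bounded scalar curvature and $\tau\not\equiv0$. Then $|\tau|$ is constant. If $\f$ is scaled so that $|\tau|^2=18$, the following hold.
\begin{enumerate}[1)]
\item The universal cover of $(M,\f)$ is isomorphic to $(\Sigma\times\R^4,\f_\Sigma)$ for a complete maximal submanifold $\Sigma\subset\HH^{3,2}$, which is unique up to the action of $\SL(4,\R)$.
\item The forms $\f(t)=\f+\frac13(e^{3t}-1)\,d\tau$, $t\in\R$, are ERP and solve the Laplacian flow. Their lifts to the universal cover are
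\[
F_t^*\f_\Sigma,\qquad F_t(x,y)=(x,e^{3t/2}y).
\]
In particular, $\f$ lifts to a steady soliton, and all the $\f(t)$ are locally isomorphic.
\end{enumerate}
\end{theorem}

The proof rests on two Liouville theorems for the leaves of $Q$. The first is due to Fine and Yao.

\begin{theorem}[\cite{FiYa}]\label{FY}
Let $(X,g)$ be a complete oriented Riemannian 4-manifold. Let $\beta_1,\beta_2,\beta_3$ be closed self-dual 2-forms with $\beta_i\W\beta_j=2G_{ij}\,dV$, where $\det(G_{ij})=1$. If $d\big(\sum_jG^{ij}\beta_j\big)=0$ for all $i$, then $G$ is constant and the $\beta_i$ span a hyperk\"ahler triple for $g$.
\end{theorem}

The second is a non-compact version of Sekigawa's theorem on almost K\"ahler Einstein manifolds \cite{Sek}, and its proof localizes his integral formula. It fails without completeness \cite{NuPr}. For maximal volume growth and curvature in $L^2$, see \cite[Thm.~1.16]{Gho}.

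\begin{lemma}\label{AK}
Let $X$ be a complete oriented Ricci-flat 4-manifold with a closed self-dual 2-form $F_0$ of constant non-zero norm. Then $F_0$ is parallel and the bundle $\Lambda^2_+$ is flat.
\end{lemma}

\begin{proof}
We may assume that $|F_0|^2=2$. Complete $F_0$ locally to a frame $F_0,F_1,F_2$ of $\Lambda^2_+$ which at each point has the form $e^{12}+e^{34}$, $e^{13}-e^{24}$, $e^{14}+e^{23}$. Write
\[
\nabla F_i=\alpha_k\otimes F_j-\alpha_j\otimes F_k,\qquad R_i=d\alpha_i+\alpha_j\W\alpha_k .
\]
Ricci-flatness means that the curvature forms are $R_i=\sum_lW_{il}F_l$, with $W$ symmetric and trace-free. Both triples $\Phi=F$ and $\Phi=R$ satisfy $d\Phi_i=\alpha_k\W\Phi_j-\alpha_j\W\Phi_k$. Hence, for both of them,
\begin{equation}\label{CS}
d(\alpha_1\W\Phi_1+\alpha_2\W\Phi_2)=R_1\W\Phi_1+R_2\W\Phi_2+2\alpha_1\W\alpha_2\W\Phi_0 .
\end{equation}
At a given point we may choose the coframe so that $\alpha_1=\ell e^1$ with $\ell\ge0$. Then $dF_0=0$ gives $\alpha_2=-\ell e^2$. In particular $\alpha_1\W F_1+\alpha_2\W F_2=0$ everywhere, and \eqref{CS} for $\Phi=F$ yields $W_{00}=-\ell^2$. Now \eqref{CS} for $\Phi=R$ reads
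\[
d\Theta=(\rho^2+2\ell^4)\,dV,\qquad\Theta=\alpha_1\W R_1+\alpha_2\W R_2,\quad\rho^2=|R_1|^2+|R_2|^2 .
\]
Here $\Theta$, $\rho$ and $\ell$ are globally defined, and $|\Theta|\le C\ell\rho$. For a compactly supported Lipschitz function $\chi\ge0$, Stokes' theorem and Young's inequality give
\[
\int\chi^4(\rho^2+\ell^4)\le C'\int|\nabla\chi|^4 .
\]
Let $r$ be the distance from a point. Take $\chi=1$ for $r\le s$, $\chi=2-\log r/\log s$ for $s\le r\le s^2$, and $\chi=0$ beyond. Since $\mathrm{Vol}(B_r)\le Cr^4$, the right-hand side is $O((\log s)^{-3})$. Letting $s\to\infty$, we get $\ell=\rho=0$. Thus $\nabla F_0=0$ and $W=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
By Theorem \ref{NormThm}, $|\tau|$ is constant, so Proposition \ref{BryProp}\,ii) applies. Choose local product coordinates $(x,y)$ in which $P$ is spanned by the $\partial_i=\partial/\partial x^i$ and $Q$ by the $y$-directions. Write $d=d_P+d_Q$ and $g_{ij}=g_\f(\partial_i,\partial_j)$. As $dV_P$ and $dV_Q$ are closed, we may assume that $dV_P=dx^{123}$, and $dV_Q$ does not depend on $x$.

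Put $\x=\tau/3$. Equation \eqref{ERP} says that $\f=dV_P+d\x$. Since $\f-dV_P$ is a section of $P^*\otimes\Lambda^2_+Q^*$, we have $d_Q\x=0$, and the forms $\beta_i=\partial_i\x$ are $d_Q$-closed and self-dual. Moreover,
\begin{equation}\label{alg}
\x\W\x=-2\,dV_Q,\qquad\beta_i\W\beta_j=2g_{ij}\,dV_Q .
\end{equation}
We also have $*\f=dV_Q+\sum g^{ij}\,\iota_{\partial_i}dV_P\W\beta_j$ and $\tau\W\f=3\,dV_P\W\x$. So $d*\f=\tau\W\f$ splits into
\begin{equation}\label{split}
\Delta_P\x=3\x,\qquad d_Q\big(\textstyle\sum_jg^{ij}\beta_j\big)=0,
\end{equation}
where $\Delta_P$ is the Laplacian in the variables $x$ for fixed $y$.

\smallskip
\emph{Step 1: the $Q$-leaves are flat.}
Let $X$ be the universal cover of a $Q$-leaf. It is complete because $M$ is. The Jacobians of the changes of the coordinates $x$ are locally constant along the leaves, so the frame $(\partial_i)$ extends to all of $X$. By \eqref{alg}, \eqref{split} and Theorem \ref{FY}, the $g_{ij}$ are constant on $X$ and the $\beta_i$ are parallel. In particular $X$ is Ricci-flat and $\Lambda^2_+$ is flat. Lemma \ref{AK}, applied to $\x$ with the opposite orientation, shows that $\x$ is parallel on $X$ and $\Lambda^2_-$ is flat. Hence $X$ is a Euclidean space.

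\smallskip
\emph{Step 2: the universal cover splits.}
Since $g_{ij}$ does not depend on $y$, the $P$-leaves are totally geodesic. By \cite{BlHe}, if a complete Riemannian manifold has a totally geodesic foliation with integrable orthogonal distribution, then its universal cover is diffeomorphic to a product whose factors give the two foliations. Thus $\widetilde M=\Sigma\times X$ with metric $g_\Sigma+g_x$. Here $g_\Sigma$ is complete, and each $g_x$ is a Euclidean metric on $X$.

\smallskip
\emph{Step 3: the affine structure of $g_x$ does not depend on $x$.}
Fix $y\in X$. By \eqref{alg} and \eqref{split}, $\x(\cdot,y)$ is a maximal isometric immersion of $\Sigma$ into the quadric $\HH^{3,2}\subset\Lambda^2T_y^*X$ defined by $dV_Q$. Its second fundamental form is
\[
\II_{ij}=\partial_i\beta_j-\textstyle\sum_l\Gamma_{ij}^l\beta_l-g_{ij}\,\x ,
\]
where $\Gamma^l_{ij}$ are the Christoffel symbols of $g_\Sigma$. The coefficients do not depend on $y$, so for fixed $x$ each $\II_{ij}$ is a closed 2-form on $X$. It is orthogonal to the $\beta_l$, hence anti-self-dual, hence harmonic for $g_x$. The Gauss equation
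\[
\Scal(g_\Sigma)=-6-\textstyle\sum g^{il}g^{jr}\langle\II_{ij},\II_{lr}\rangle
\]
shows that it is bounded on $X$, because $\langle\cdot,\cdot\rangle$ is negative definite on anti-self-dual forms. By Liouville's theorem $\II_{ij}$ is parallel, and then so is $\partial_i\beta_j$.

The metric $g_x$ is a pointwise algebraic function of the $\beta_j$ and of $dV_Q$. Therefore $\partial_ig_x$ is parallel for $g_x$, which means that the Levi-Civita connection of $g_x$ does not depend on $x$.

\smallskip
We may thus identify $X$ with $\R^4$ in such a way that $dV_Q=\nu$ and $\x$ does not depend on $y$. Then $\x$ embeds $\Sigma$ in $\HH^{3,2}$ as a complete maximal submanifold, and $\f$ lifts to $\f_\Sigma$. Uniqueness follows from Section \ref{model}. This proves 1).

The lift of $\f(t)$ is $dV_\Sigma+e^{3t}d\x=F_t^*\f_\Sigma$. It is therefore ERP, with torsion form $F_t^*(3\x)=3e^{3t}\x$. The exterior derivative of this form equals $\partial_t\f(t)$, which proves 2).
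\end{proof}

The ideal boundary of $\HH^{3,2}/\pm1$ is the space of isotropic lines in $\Lambda^2(\R^4)^*$, that is, the Grassmannian $\mathrm{Gr}_2(\R^4)$. An embedded topological 2-sphere in it is \emph{non-negative} if the span of any three of its points contains no negative definite 2-plane. By \cite[Thm.~A]{SST}, taking the ideal boundary is a bijection from complete maximal 3-submanifolds of $\HH^{3,2}/\pm1$ to non-negative 2-spheres. Replacing $\Sigma$ by $-\Sigma$ amounts to changing the sign of $\f_\Sigma$, so we obtain the following classification.

\begin{corollary}
Up to isomorphism and multiplication by non-zero constants, the simply connected complete ERP structures with bounded scalar curvature and $\tau\not\equiv0$ are in bijection with the $\SL(4,\R)$-orbits of non-negative 2-spheres in $\mathrm{Gr}_2(\R^4)$.
\end{corollary}

\begin{remark}
Completeness cannot be dropped from Theorem \ref{MainThm}\,1). The examples of \cite{Bal} with $A\ne0$ or $N\neq0$ have constant torsion norm, but they are not locally of the form $\f_\Sigma$.
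\end{remark}

\section{Compact manifolds and asymptotic behaviour}\label{CptSect}

Let $M$ be compact and let $\f$ be ERP with $|\tau|^2=18$. By Theorem \ref{MainThm} and \eqref{Aut}, $M=\Gamma\backslash(\Sigma\times\R^4)$ for a discrete subgroup $\Gamma\subset G_\Sigma\ltimes\R^4$. We denote by $\Gamma'\subset\SL(4,\R)$ the group of linear parts of its elements.

\begin{theorem}\label{CptThm}
The group $\Lambda=\Gamma\cap\R^4$ is a lattice in $\R^4$. The group $\Gamma'\subset\SL(\Lambda)\cong\SL(4,\Z)$ acts properly discontinuously and cocompactly on $\Sigma$. Hence the $Q$-leaves are compact and are the fibres of a map onto the 3-orbifold $\Gamma'\backslash\Sigma$, and a finite cover of $M$ is a $T^4$-bundle over a closed aspherical 3-manifold.
\end{theorem}

The first step is Corlette's argument that a flat bundle with a harmonic metric is semisimple \cite{Cor}.

\begin{lemma}\label{ss}
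The representation of $\Gamma'$ on $\R^4$ is completely reducible.
\end{lemma}

\begin{proof}
Since $\det g_x$ is constant, the equation $\Ric|_Q=0$ for $g_\Sigma+g_x$ reads
\[
\Delta g_x=\textstyle\sum_i(\partial_ig_x)\,g_x^{-1}(\partial_ig_x),
\]
where $(\partial_i)$ is orthonormal at the point considered. Let $V\subset\R^4$ be an invariant subspace and put $u(x)=\log\det(g_x|_V)$. Let $b_i$ be the off-diagonal block of $\partial_ig_x$ in the $g_x$-orthogonal splitting $V\oplus V^\perp$. The equation above gives $\Delta u=\sum|b_i|^2$.

The group $\Gamma'$ changes $u$ by additive constants, so $\nabla u$ descends to a vector field on $M$ with divergence $\sum|b_i|^2$. Integrating over $M$, we get $b_i=0$. Thus $V^\perp$ does not depend on $x$, and it is an invariant complement of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CptThm}]
Let $G_0$ be the identity component of the closure of $\Gamma'$, and let $\Gamma_0=\Gamma\cap(G_0\ltimes\R^4)$. Since $G_\Sigma\ltimes\R^4$ acts properly, $\Gamma$ is cocompact in $\overline{\Gamma'}\ltimes\R^4$. So $\Gamma_0$ is cocompact in the open subgroup $G_0\ltimes\R^4$. We show that $G_0$ is trivial.

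We first see that $\Gamma_0$ is nilpotent, by the classical argument behind Bieberbach's theorem (cf.~\cite{CaDa}). The affine group has a Zassenhaus neighbourhood $\mathcal Z$ of the identity: the intersection of $\mathcal Z$ with any discrete subgroup lies in a connected nilpotent Lie subgroup \cite[Thm.~8.16]{Rag}. The linear parts of $\Gamma_0$ are dense in the connected group $G_0$, so $\Gamma_0$ is generated by elements whose linear part is as close to the identity as we wish. Any finite set of such elements can be conjugated into $\mathcal Z$ by a dilation, so it generates a nilpotent group of uniformly bounded class. Hence $\Gamma_0$ and $G_0$ are nilpotent.

The group $G_0$ is normal in $\overline{\Gamma'}$, so it acts completely reducibly by Lemma \ref{ss} and Clifford's theorem. By Lie's theorem, it is then abelian and diagonalizable over $\C$. Let $V$ be the quotient of $\R^4$ by the subspace of $G_0$-fixed vectors. No weight of $G_0$ on $V$ is trivial, so by density there is $\gamma\in\Gamma_0$ whose linear part does not have the eigenvalue $1$ on $V$.

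Consider the affine action of $\Gamma_0$ on $V$. It contains no non-trivial translation, since the iterated commutators of such a translation with $\gamma$ would never vanish. Hence $\Gamma_0$ acts through an abelian group, and it fixes the unique fixed point $v$ of $\gamma$. The map $h\mapsto h^{-1}(v)$ then sends the compact space $\Gamma_0\backslash(G_0\ltimes\R^4)$ continuously onto $V$. So $V=0$ and $G_0$ is trivial.

Thus $\Gamma'$ is discrete and $\Lambda=\Gamma_0$ is a lattice. The other assertions follow from the properness of the action of $G_\Sigma$, Selberg's lemma, and the fact that $\Sigma\cong\R^3$.
\end{proof}

Conversely, suppose that a torsion-free group $\Gamma'\subset\SL(\Lambda)$ preserves a complete maximal submanifold $\Sigma$ and acts cocompactly on it. Then $\f_\Sigma$ descends to the compact manifold $(\Gamma'\ltimes\Lambda)\backslash(\Sigma\times\R^4)$.

The next result sharpens the description in \cite[Sect.~5]{FiRa}, which concerns the volumes of $M$ and of the leaves.

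\begin{corollary}
The curvature of $g_{\f(t)}$ is bounded uniformly in $t\in\R$. Moreover:
\begin{enumerate}[1)]
\item as $t\to-\infty$, $(M,g_{\f(t)})$ converges in the Gromov--Hausdorff sense to $\Gamma'\backslash\Sigma$;
\item as $t\to+\infty$, for almost every $q\in M$, $(M,\f(t),q)$ converges in the pointed smooth sense to the steady soliton $(\Sigma\times\R^4,\f_\Sigma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
All the metrics are locally isometric to $g_\f$, which gives the curvature bound. They lift to $g_\Sigma+e^{3t}g_x$, so the fibres of $M\to\Gamma'\backslash\Sigma$ have diameter $O(e^{3t/2})$. This proves 1).

For almost every $q$, a lift $(x,y)$ has the property that no non-trivial element of $\Gamma$ fixes $y$. Now $(M,\f(t))$ is the quotient of $(\Sigma\times\R^4,\f_\Sigma)$ by the conjugate of $\Gamma$ under the dilation of ratio $e^{3t/2}$ centred at $y$. Only finitely many elements of $\Gamma'$ move $x$ by less than a given distance, and the images of $y$ under the corresponding elements of $\Gamma$ form a discrete set. Hence any given ball about $(x,y)$ embeds in the quotient for large $t$. This proves 2).
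\end{proof}

\section{Examples}\label{ExSect}

Bryant's example $(\SL(2,\C)\ltimes\C^2)/\mathrm{SU}(2)$ is $\f_\Sigma$ for the totally geodesic $\Sigma=\HH^3$ \cite{Bal}, and in this case $G_\Sigma\supset\SL(2,\C)$. It is stated in \cite[Ex.~1]{Bry}, and repeated for instance in \cite{FiRa,KaLa,Bal}, that it has a compact quotient. This is not the case.

\begin{proposition}
No ERP structure on a compact manifold is locally isomorphic to Bryant's example.
\end{proposition}

\begin{proof}
Maximal submanifolds are real analytic, so such a manifold would have $\Sigma=\HH^3$ up to congruence. Let $0\ne v\in\Lambda$. Since $\Gamma'$ preserves $\Lambda$ and acts cocompactly on $\Sigma$, we have $\inf_xg_x(v,v)>0$. But $g_{A^{-1}x}(v,v)=g_x(Av,Av)$ for $A\in\SL(2,\C)$, and $Av$ can be arbitrarily small.
\end{proof}

The other compact examples, constructed in \cite{KaLa,Bal}, are not affected. We now show that there are many more.

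\begin{theorem}\label{ExThm}
There are infinitely many compact ERP manifolds, pairwise not locally isomorphic up to scale, whose metrics are not locally homogeneous. Each of them is a $T^4$-bundle over the product of a closed surface and a circle.
\end{theorem}

The idea is to find a surface group over a real quadratic field whose two Galois conjugates are both Fuchsian but are not conjugate to each other.

\begin{example}\label{Ex}
Let $n\ge3$ be an integer and $D=3n^2-14$. Since $3$ is not a square modulo $7$ and $49\nmid14$, the number $D$ is not a square. Let $k_n=\Q(\sqrt D)$, with ring of integers $\mathcal O$, and consider the elements
\[
A=\begin{pmatrix}\frac{n+1}2&\frac{\sqrt D-1}2\\[3pt]\frac{\sqrt D+1}6&\frac{n-1}2\end{pmatrix},\qquad B=\begin{pmatrix}2&3\\1&2\end{pmatrix}
\]
of $\SL(2,k_n)$. We have $\tr A=n$, $\tr B=4$ and $\tr AB=2n+\sqrt D$. Therefore
\[
\tr[A,B]=(\tr A)^2+(\tr B)^2+(\tr AB)^2-\tr A\,\tr B\,\tr AB-2=0 .
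\]
Two elements of $\SL(2,\R)$ whose commutator has trace zero generate in $\mathrm{PSL}(2,\R)$ a cocompact Fuchsian group, namely that of a torus with one cone point of angle $\pi$ (see \cite{PuRo} and \cite[Sect.~3]{Gol}). This applies to both real embeddings of $k_n$. So a torsion-free subgroup $\Pi$ of finite index in $\langle A,B\rangle$ is a closed surface group with two Fuchsian representations $\rho_\pm:\Pi\to\SL(2,\R)$.

The three traces above lie in $\mathcal O$, so the $\mathcal O$-span of $I,A,B,AB$ is a ring containing $\langle A,B\rangle$. Applying this ring to $\mathcal O^2$, we obtain a $\Pi$-invariant $\mathcal O$-module $\Lambda\subset k_n^2$. It is a lattice in $k_n^2\otimes_\Q\R=V_+\oplus V_-\cong\R^4$, where $\Pi$ acts on $V_\pm$ by $\rho_\pm$. Let $\varepsilon>1$ be a unit of $\mathcal O$ of norm one. It preserves $\Lambda$, commutes with $\Pi$, and acts on $V_\pm$ by $\varepsilon^{\pm1}$.

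Orient $V_\pm$ so that $\rho_+$ and $\rho_-$ induce the same orientation on the surface, and let $\nu$ be the product volume form. There is an orthogonal splitting
\[
\Lambda^2(\R^4)^*=(V_+^*\otimes V_-^*)\oplus(\Lambda^2V_+^*\oplus\Lambda^2V_-^*)=\R^{2,2}\oplus\R^{1,1}.
\]
We identify $\R^{2,2}$ with the $2\times2$ matrices $p$, with quadratic form $-\det p$ and with $\Pi$ acting by $p\mapsto\rho_+p\rho_-^{-1}$. The quadric $\{\det p=1\}$ is anti-de Sitter space. By \cite{Mes,BBZ}, a pair of Fuchsian representations with the same orientation preserves a complete maximal disc in $\mathrm{PSL}(2,\R)$ and acts on it freely, properly discontinuously and cocompactly. We lift this disc to $S\subset\{\det p=1\}$. Passing to a subgroup of index two if necessary, we may assume that $\Pi$ preserves $S$.

Let $C\subset\R^{1,1}$ be a branch of the hyperbola $\langle q,q\rangle=-1$, and set
\[
\Sigma_n=\left\{\sqrt{2/3}\;p+\sqrt{1/3}\;q\ :\ p\in S,\ q\in C\right\}\subset\HH^{3,2}.
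\]
The induced metric $\frac23g_S+\frac13g_C$ is complete. From $\Delta_Sp=2p$ and $\Delta_Cq=q$ we get $\Delta\x=3\x$, so $\Sigma_n$ is maximal. The group $\Pi$ acts trivially on $C$. The unit $\varepsilon$ acts trivially on $S$ and by a non-trivial translation on $C$. Hence $\Gamma'=\Pi\times\langle\varepsilon\rangle\subset\SL(\Lambda)$ acts freely and cocompactly on $\Sigma_n$, and
\[
M_n=(\Gamma'\ltimes\Lambda)\backslash(\Sigma_n\times\R^4)
\]
is a compact ERP manifold. It is a $T^4$-bundle over $(\Pi\backslash S)\times S^1$.
\end{example}

\begin{proof}[Proof of Theorem \ref{ExThm}]
The curvature of $S$ is $-1+\frac12|\II|^2$, and $\II$ is the real part of a holomorphic quadratic differential on $\Pi\backslash S$. This surface has genus at least two, so $\II$ has zeros.

Suppose that $\II\equiv0$. Then $\Pi$ preserves the normal line $\R p$ of the linear span of $S$, and $\det p\neq0$. So $\rho_+(\gamma)$ is conjugate to $\pm\rho_-(\gamma)$ for all $\gamma\in\Pi$. This fails for the non-trivial powers of $AB$ lying in $\Pi$, because $2n+\sqrt D>2n-\sqrt D>2$.

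Hence the curvature of $S$ is not constant, and neither is the scalar curvature of the $P$-leaves. Since $P$ is determined by the Ricci tensor, the metric of $M_n$ is not locally homogeneous.

Suppose now that $M_n$ and $M_m$ are locally isomorphic. By Section \ref{model} and analyticity, $\Sigma_n$ and $\Sigma_m$ are congruent. At the points where the curvature of $S$ is non-zero, the kernel of the Ricci tensor of $\Sigma_n$ is $TC$, and these lines span $\R^{1,1}$. So the congruence preserves the splittings $\R^{2,2}\oplus\R^{1,1}$ and identifies the two maximal surfaces.

The stabilizer of $S$ in $\mathrm O(2,2)$ is discrete, because it preserves the infinite discrete set of zeros of $\II$. It therefore contains both surface groups with finite index. So $\rho_+(\Pi)$ for $n$ is commensurable, up to conjugacy, with $\rho_+(\Pi)$ or $\rho_-(\Pi)$ for $m$. The field generated by the squares of the traces is a commensurability invariant \cite[Sect.~3.3]{MaRe}. For $\langle A,B\rangle$ it equals $k_n$, since $(\tr AB)^2\notin\Q$. Thus $k_n=k_m$.

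Finally, infinitely many primes divide some value of $3n^2-14$. Replacing $n$ by $n+l$ if necessary, each such prime $l>7$ divides some value exactly once, and then it ramifies in $k_n$. So infinitely many different fields $k_n$ occur.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bal} G.~Ball, \emph{Quadratic closed $\G_2$-structures}, J. London Math. Soc. 107 (2023); arXiv:2006.14155.

\bibitem{Bar} D.~Baraglia, \emph{Moduli of coassociative submanifolds and semi-flat $\G_2$-manifolds}, J. Geom. Phys. 60 (2010).

\bibitem{BBZ} T.~Barbot, F.~B\'eguin, A.~Zeghib, \emph{Constant mean curvature foliations of globally hyperbolic spacetimes locally modelled on $AdS_3$}, Geom. Dedicata 126 (2007).

\bibitem{BlHe} R.~A.~Blumenthal, J.~J.~Hebda, \emph{De Rham decomposition theorems for foliated manifolds}, Ann. Inst. Fourier 33 (1983).

\bibitem{Bry} R.~L.~Bryant, \emph{Some remarks on $\G_2$-structures}, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

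\bibitem{BrXu} R.~L.~Bryant, F.~Xu, \emph{Laplacian flow for closed $\G_2$-structures: short time behavior}, arXiv:1101.2004.

\bibitem{CaDa} Y.~Carri\`ere, F.~Dal'bo, \emph{G\'en\'eralisations du premier th\'eor\`eme de Bieberbach sur les groupes cristallographiques}, Enseign. Math. 35 (1989).

\bibitem{Cor} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{FiYa} J.~Fine, C.~Yao, \emph{A report on the hypersymplectic flow}, Pure Appl. Math. Q. 15 (2019); arXiv:2001.11755.

\bibitem{FiRa} A.~Fino, A.~Raffero, \emph{A class of eternal solutions to the $\G_2$-Laplacian flow}, J. Geom. Anal. 31 (2021); arXiv:1807.01128.

\bibitem{Gho} P.~Ghosh, \emph{Mass and rigidity in almost K\"ahler geometry}, arXiv:2603.08627.

\bibitem{Gol} W.~M.~Goldman, \emph{The modular group action on real $\SL(2)$-characters of a one-holed torus}, Geom. Topol. 7 (2003).

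\bibitem{KaLa} I.~Kath, J.~Lauret, \emph{A new example of a compact ERP $\G_2$-structure}, Bull. London Math. Soc. 53 (2021); arXiv:2005.02462.

\bibitem{Ken} A.~Kennon, \emph{Properties and perturbations of extremally Ricci-pinched $\G_2$-structures}, arXiv:2609.34154.

\bibitem{Lau} J.~Lauret, \emph{Laplacian solitons: questions and homogeneous examples}, Differential Geom. Appl. 54 (2017).

\bibitem{LaNi} J.~Lauret, M.~Nicolini, \emph{Extremally Ricci pinched $\G_2$-structures on Lie groups}, Comm. Anal. Geom. 30 (2022); arXiv:1902.06375.

\bibitem{LaNi2} J.~Lauret, M.~Nicolini, \emph{The classification of ERP $\G_2$-structures on Lie groups}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{Lin} C.~Lin, \emph{Laplacian solitons and symmetry in $\G_2$-geometry}, J. Geom. Phys. 64 (2013).

\bibitem{MaRe} C.~Maclachlan, A.~W.~Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

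\bibitem{Mes} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem{NuPr} P.~Nurowski, M.~Przanowski, \emph{A four-dimensional example of a Ricci-flat metric admitting almost-K\"ahler non-K\"ahler structure}, Classical Quantum Gravity 16 (1999).

\bibitem{PuRo} N.~Purzitsky, G.~Rosenberger, \emph{Two generator Fuchsian groups of genus one}, Math. Z. 128 (1972).

\bibitem{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Sek} K.~Sekigawa, \emph{On some compact Einstein almost K\"ahler manifolds}, J. Math. Soc. Japan 39 (1987).

\bibitem{SST} A.~Seppi, G.~Smith, J.~Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, arXiv:2305.15103.

\end{thebibliography}

\end{document}
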